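# The Payne–Pólya–Weinberger and Kohler-Jobin inequalities for the Robin Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a dimension $n\ge2$ and a Robin parameter $\beta>0$. We prove that, among bounded Lipschitz domains with a given first Robin eigenvalue, the ball is the unique maximizer of the second eigenvalue and the unique minimizer of the torsional rigidity. The first result extends the Ashbaugh–Benguria theorem to every positive Robin parameter. The second extends Kohler-Jobin's theorem and answers a question of Buttazzo, Cito and Solombrino in the full range of exponents.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz open set, and let $\beta>0$. On $H^1(\Omega)$ put
$$\mathcal E(v,w)=\int_\Omega\nabla v\cdot\nabla w+\beta\int_{\partial\Omega}vw .$$
Let $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the eigenvalues of this form, that is, of $-\Delta$ with $\partial_\nu u+\beta u=0$. The Robin torsional rigidity is
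$$T(\Omega)=\max_{v\in H^1(\Omega)}\Big(2\int_\Omega v-\mathcal E(v,v)\Big).$$

For Dirichlet conditions, two classical theorems compare $\Omega$ with the ball that has the same first eigenvalue. That ball has the larger second eigenvalue: this is the Payne–Pólya–Weinberger conjecture, proved by Ashbaugh and Benguria [AB1, AB2]. It also has the smaller torsional rigidity: this is a conjecture of Pólya and Szegő, proved by Kohler-Jobin [KJ]. We prove both statements for Robin conditions.

### Previous results

At fixed volume, the ball minimizes $\lambda_1$ (Bossel [Bo], Daners [Da]) and maximizes $T$ (Bucur and Giacomini, see [BG]).

*The second eigenvalue.* Payne and Schaefer [PS] proved that $\lambda_2/\lambda_1\le1+4/n$ when $\beta$ exceeds a threshold depending on $\Omega$. They asked for a sharp comparison with the ball, and the question was restated by Henrot [He, Open problem 15].

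At fixed volume no such comparison holds, because the ratio is unbounded. See Bucur's example in [La], and [DSu] for connected domains. The best general upper bounds we know are those of Dai and Shi [DSh] and their refinement by Dai and Sun [DSu]. These bounds involve the volume of $\{u>\max_{\partial\Omega}u\}$, where $u$ is the first eigenfunction, and they give a comparison with the ball of equal volume when that set is large enough. The obstacle, identified in [DSh], is that Chiti's comparison argument [Ch] breaks down on level sets that meet $\partial\Omega$.

*Torsion.* Buttazzo, Cito and Solombrino [BCS] proved that the infimum of $\lambda_1T^\alpha$ at fixed volume is positive if and only if $\alpha\le1/(n+1)$. Their question (Q1) asks whether the ball is the minimizer for all such $\alpha$, or at least for small $\alpha>0$.

### New results

The function $r\mapsto\lambda_1(B_r)$ decreases strictly from $\infty$ to $0$. Hence there is a unique $\rho>0$ with
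$$\lambda_1(B_\rho)=\lambda_1(\Omega).$$
The same parameter $\beta$ is used on $\Omega$ and on the ball.

**Theorem 1.** *We have $\lambda_2(\Omega)\le\lambda_2(B_\rho)$. If $\Omega$ is connected, equality holds only when $\Omega$ is a ball.*

**Theorem 2.** *We have $T(\Omega)\ge T(B_\rho)$, with equality only when $\Omega$ is a ball. Equivalently, the ball uniquely minimizes $\lambda_1$ among sets of given torsional rigidity.*

**Corollary 3.** *For $0<\alpha\le1/(n+1)$, the ball is the unique minimizer of $\lambda_1T^\alpha$ among bounded Lipschitz open sets of given volume.*

Corollary 3 answers (Q1), and by [BCS] its range of exponents is optimal.

Theorem 1 determines all possible pairs of first two Robin eigenvalues. Let $\Lambda(x)$ be the second eigenvalue of the ball whose first eigenvalue is $x$. Then the range of $(\lambda_1,\lambda_2)$ is exactly $\{(x,x'):0<x\le x'\le\Lambda(x)\}$, since each such pair is attained by two disjoint balls. We do not address Laugesen's fixed-volume conjecture for convex domains [La, Conjecture G].

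### Method

We start from the level-set argument of Alvino, Nitsch and Trombetti [ANT], whose equality case was analysed by Masiello and Paoli [MP]. One splits the boundary of a superlevel set into its parts inside $\Omega$ and on $\partial\Omega$, and applies the isoperimetric and Cauchy–Schwarz inequalities. As in [MP], equality in the final result then forces equality in the isoperimetric inequality.

We apply this argument to the first eigenfunction, keep the part on $\partial\Omega$ as an unknown, and eliminate it using Bossel's identity [Bo, Da]. This gives a system of differential inequalities that remains valid on level sets meeting the boundary (Section 3). Two different Lyapunov-type arguments for this system then replace Chiti's comparison (Sections 4 and 5).

A bounded Lipschitz open set has finitely many components. Its spectrum is the union of their spectra, and $T$ is additive. Passing to a component that carries $\lambda_1$, **we may assume that $\Omega$ is connected** in proving Theorems 1 and 2.

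## 2. The comparison ball

Write
$$N=n-1,\qquad \lambda=\lambda_1(\Omega),\qquad s(r)=|B_r|,\qquad I(r)=s'(r)=ns(r)/r,$$
and define $R$ by $s(R)=|\Omega|$.

Let $z$ be the regular solution of $z''+Nz'/r+\lambda z=0$ with $z(0)=1$, and let $d_1<d_2<\cdots$ be its positive zeros. The product formula for Bessel functions gives
$$h:=-\frac{z'}z=\sum_k\frac{2r}{d_k^2-r^2}\qquad\text{on }[0,d_1).$$
So $h$ is an odd power series with positive coefficients. In particular, $h$ is convex and increases from $0$ to $\infty$, and $h/r$ is increasing. Moreover,
$$h'=\lambda+h^2-\frac{Nh}r,\qquad h'\ge\frac hr\ge\frac\lambda n,\qquad Ihz=\lambda\int_0^r zI .\tag{2.1}$$

The radius $\rho\in(0,d_1)$ is determined by $h(\rho)=\beta$. Put
$$\delta=\beta-h,\qquad q(r)=\lambda+\beta^2-\frac{N\beta}r,\qquad Q(r)=\frac{rq(r)}\beta .$$
Since $q(\rho)=h'(\rho)\ge\beta/\rho$ and $Q$ is increasing,
$$Q(r)\ge1\qquad\text{for }r\ge\rho.\tag{2.2}$$

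## 3. The level-set system

Let $u$ be the positive first eigenfunction. On a bounded Lipschitz domain, $u\in C(\overline\Omega)$ and $\min_{\overline\Omega}u>0$ [Ni, AEG]. Testing the equation with $\phi^2u$ gives
$$\mathcal E(\phi u,\phi u)=\lambda\int_\Omega\phi^2u^2+\int_\Omega u^2|\nabla\phi|^2\qquad\text{for }\phi\in H^1(\Omega)\cap L^\infty(\Omega).\tag{3.1}$$

Let $t_-=\min u$ and $t_+=\max u$. For $t\in[t_-,t_+]$, with level sets taken inside $\Omega$, define
$$\mu(t)=|\{u>t\}|,\qquad K(t)=\int_{\{u>t\}}\frac{|\nabla u|^2}{u^2},\qquad F(t)=\int_{\{u=t\}}|\nabla u|\,d\mathcal H^{n-1}.$$
The interior and exterior parts of the boundary of $\{u>t\}$ are measured by
$$p(t)=\mathcal H^{n-1}(\{x\in\Omega:u=t\}),\qquad E(t)=\mathcal H^{n-1}(\{x\in\partial\Omega:u>t\}).$$

The function $u$ is analytic and nonconstant, so its critical set has measure zero. By the coarea formula, $\mu$ and $K$ are absolutely continuous, with
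$$-\mu'(t)=\int_{\{u=t\}}\frac{d\mathcal H^{n-1}}{|\nabla u|},\qquad -K'(t)=\frac{F(t)}{t^2}.$$
Sard's theorem and connectedness give $\mu'<0$ a.e., so $\mu$ has an absolutely continuous inverse.

Let $U(r)=\mu^{-1}(s(r))$ be the profile of the Schwarz rearrangement of $u$. It is positive, strictly decreasing and absolutely continuous on $[0,R]$. The substitution $t=U(r)$ preserves null sets in both directions. Define
$$y=-\frac{U'}U,\qquad H=\lambda s+K(U),\qquad a=\frac HI,\qquad \kappa=\Big(\frac{F(U)\,y}{UI}\Big)^{1/2}.$$
Then $H$ is absolutely continuous and $H'=I(\lambda+\kappa^2)$. For continuous $\Psi$,
$$\int_\Omega\Psi(u)=\int_0^R\Psi(U)I,\qquad \int_\Omega\Psi(u)\frac{|\nabla u|^2}{u^2}=\int_0^R\Psi(U)\kappa^2I.\tag{3.2}$$
If $\Omega$ is a ball, then $y=a=\kappa=h$.

**Proposition 4.** *We have $a(0+)=0$, and there is a first radius $\sigma\in(0,R]$ with $a(\sigma)=\beta$. Unless $\Omega$ is a ball, $\sigma<R$. Almost everywhere on $(0,\sigma)$,*
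$$a'=\lambda+\kappa^2-\frac{Na}r,\qquad 0\le\kappa\le a,\qquad(\beta-a)\,y\le\kappa(\beta-\kappa).\tag{3.3}$$
*Moreover, $\rho\le\sigma$, and $a\le h$ on $(0,\rho]$.*

*Proof.* Testing the equation with $(1/t-1/u)_+$ gives
$$K(t)\le\lambda\int_\Omega(u/t-1)_+\le\lambda\frac{t_+}{t_-}\mu(t).$$
Hence $a(r)=O(r)$.

Testing with $1/u$ gives $H(R)=\beta\,\mathcal H^{n-1}(\partial\Omega)$. By the isoperimetric inequality, $a(R)\ge\beta$, strictly unless $\Omega$ is a ball. This proves the first assertions.

The equation in (3.3) follows from $H'=I(\lambda+\kappa^2)$. For the inequalities, test with $u^{-1}\min\{1,(u-t)_+/\varepsilon\}$ and let $\varepsilon\downarrow0$. This gives Bossel's identity
$$\frac{F(t)}t+\beta E(t)=\lambda\mu(t)+K(t)\qquad\text{for a.e. }t.$$
Take $t=U(r)$, multiply by $y/I$, and put $e=E(t)y/I\ge0$. We obtain
$$ay=\kappa^2+\beta e.\tag{3.4}$$

For a.e. $t$, the isoperimetric inequality for $\{u>t\}$ gives $I\le p+E$. By Cauchy–Schwarz, $p^2\le F|\mu'|=FI/(ty)$, which says $py/I\le\kappa$. Hence
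$$y\le\kappa+e.\tag{3.5}$$
Subtracting (3.4) from $\beta$ times (3.5) gives the last inequality in (3.3). Since $a\le\beta$ on $(0,\sigma)$, we also have $\kappa^2+\beta e=ay\le a\kappa+\beta e$. Thus $\kappa\le a$.

Finally, put $W=I(h-a)$ on $[0,\min(\rho,\sigma)]$. Then $W(0)=0$ and
$$W'=I(h^2-\kappa^2)=(h+a)W+I(a^2-\kappa^2).\tag{3.6}$$
The last term is nonnegative, so $W\ge0$ by Gronwall's lemma. If $\sigma<\rho$, this would give $\beta=a(\sigma)\le h(\sigma)<\beta$. Hence $\rho\le\sigma$. ∎

Define
$$P(r,\xi)=\lambda(\beta-2\xi)+\Big(\frac Nr-\beta\Big)\xi^2.$$

**Lemma 5.** *Almost everywhere on $(0,\sigma)$,*
$$\big(IU^2(\beta-a)\big)'\ge-q\,IU^2,\tag{3.7}$$
$$\big(IU^2a(\beta-a)\big)'\ge P(r,a)\,IU^2.\tag{3.8}$$
*On $(0,\rho)$ we have $(Iz^2h\delta)'=P(r,h)Iz^2$.*

*Proof.* Divide the left sides by $IU^2$ and use (3.3). The first becomes
$$\frac{N\beta}r-\lambda-\kappa^2-2(\beta-a)y\ \ge\ -q+(\beta-\kappa)^2 .$$
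The second becomes
$$\frac{Na^2}r+(\beta-2a)(\lambda+\kappa^2)-2a(\beta-a)y\ \ge\ P(r,a)+\beta(a-\kappa)^2 .$$
The last assertion is the same computation with $U=z$ and $y=a=\kappa=h$. ∎

## 4. Proof of Theorem 1

### 4.1 The trial profile

By separation of variables (see [DSu, Appendix]), $\lambda_2(B_\rho)$ has the eigenfunctions $\zeta(|x|)x_i/|x|$, where
$$\zeta(r)=r^{1-n/2}J_{n/2}\big(\sqrt{\lambda_2(B_\rho)}\,r\big)$$
is positive on $(0,\rho]$. Put
$$\Gamma=\lambda_2(B_\rho)-\lambda>0,\qquad g=\frac\zeta z,\qquad\gamma=\frac{g'}g,\qquad\omega=r\gamma,\qquad D(r)=\Gamma r^2-N .$$
The functions $g$ and $\omega$ are analytic on $[0,\rho]$. They satisfy $g(0)=0$, $g'(0)>0$, $\omega(0)=1$ and $\omega(\rho)=0$, together with
$$(Iz^2g')'=-\frac D{r^2}\,Iz^2g,\tag{4.1}$$
$$\omega'=S(r,\omega),\qquad S(r,C):=\frac{(1-C)(C+N)}r+2Ch-\Gamma r.\tag{4.2}$$

The next lemma is due to Ashbaugh and Benguria in the Dirichlet case, and appears in [DSh, DSu] for Robin conditions. We include the short proof.

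**Lemma 6.** *We have $D(\rho)>0$. On $(0,\rho)$, $0<\omega\le1$ and $\omega'\le0$.*

*Proof.* The function $Iz^2g'$ vanishes at $0$ and at $\rho$, and $D$ is strictly increasing. By (4.1), $D$ must change sign in $(0,\rho)$, and $Iz^2g'$ first increases and then decreases. So $D(\rho)>0$ and $\omega>0$.

Suppose $\omega>1$ somewhere. Then some level $C>1$ is attained at points $r_1<r_2$ with $\omega'(r_1)\ge0\ge\omega'(r_2)$. This is impossible, because $S(r,C)/r$ is strictly increasing in $r$.

Suppose $\omega'(r_2)>0$. Then $C=\omega(r_2)$ lies in $(0,1)$. This level is also attained at points $r_1<r_2$ and $r_3>r_2$ where $\omega'\le0$. That contradicts the convexity of $S(\cdot,C)$. ∎

We also need a lower bound on the logarithmic derivative of $\omega/\delta$. This is the main new fact about the ball.

**Lemma 7.** *The function $\Theta=\omega/\delta$ is analytic and positive on $[0,\rho]$, and*
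$$\Theta'/\Theta\ge-\gamma-\delta\qquad\text{on }(0,\rho).\tag{4.3}$$
*Moreover,*
$$\frac NQ-\frac{2N}D\le2\qquad\text{on }[\rho,\infty).\tag{4.4}$$

*Proof.* Both $\omega$ and $\delta$ have simple zeros at $\rho$, since $\omega'(\rho)=-D(\rho)/\rho$ and $\delta'(\rho)=-q(\rho)$. This gives the first claim.

We have
$$\gamma'=-\gamma^2+\Big(2h-\frac Nr\Big)\gamma-\frac D{r^2},\qquad h'=q-\delta\Big(\beta+h-\frac Nr\Big).$$
Therefore
$$\frac{\Theta'}\Theta=\frac1r+\frac{\gamma'}\gamma+\frac{h'}\delta=\frac1r+\frac q\delta-\frac D{r^2\gamma}-\gamma-\delta .$$
Put $A=\delta+rq=(\lambda+\beta^2)r-(N-1)\beta-h$. The last identity becomes
$$X:=A\Theta-D=r\delta\,\big(\Theta'+(\gamma+\delta)\Theta\big).\tag{4.5}$$
Note that $X(0)=1$ and $X(\rho)=0$. To prove (4.3) we must show that $X\ge0$.

The function $A$ is concave, and $A(0)\le0<A(\rho)$. So it has a zero $r_0\in[0,\rho)$ with $A\le0$ on $[0,r_0]$ and $A\ge0$ on $[r_0,\rho]$.

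Suppose that $(r_1,r_2)$ is a component of $\{X<0\}$. Then $X(r_1)=X(r_2)=0$, and by (4.5) $\Theta$ is decreasing on $[r_1,r_2]$. Fix $\bar r\in(r_1,r_2)$ and consider the concave function
$$\Xi=\Theta(\bar r)A-D .$$
It satisfies $\Xi(\bar r)<0$ and $\Xi(r_i)=(\Theta(\bar r)-\Theta(r_i))A(r_i)$. Hence
$$r_1\le r_0\ \Longrightarrow\ \Xi(r_1)\ge0,\qquad\qquad r_2\ge r_0\ \Longrightarrow\ \Xi(r_2)\ge0 .$$
By concavity, $\Xi$ cannot be nonnegative at points on both sides of $\bar r$. So $r_0\notin[r_1,r_2]$.

This holds for every component of $\{X<0\}$, so $X(r_0)\ge0$. Consequently $\Xi(r_0)=-D(r_0)=X(r_0)\ge0$. If $r_0<r_1$, then $\Xi$ is nonnegative at $r_0$ and $r_2$. If $r_0>r_2$, then $\Xi$ is nonnegative at $r_1$ and $r_0$. Both cases contradict concavity, which proves (4.3).

Since $X\ge0$ and $X(\rho)=0$, we have $X'(\rho)\le0$. Differentiating the two expressions in (4.5) at $\rho$ gives
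$$X'=A'\Theta+A\Theta'-D'\qquad\text{and}\qquad X'=-A\Theta'.$$
Adding them yields $A'\Theta\le D'$ at $\rho$. At that point $A'=N\beta/\rho$, $\Theta=D/(\beta Q)$ and $D'=2(D+N)/\rho$. This is (4.4) at $r=\rho$.

For $r\ge\rho$, inequality (4.4) is equivalent to $\Gamma r^2(N-2Q)\le N^2$. Since $rQ'=Q+N$, the left side has derivative $-6\Gamma rQ<0$. So (4.4) holds for all $r\ge\rho$. ∎

### 4.2 A substitute for Chiti's comparison

Extend $g$ by the constant $g(\rho)$ on $[\rho,\infty)$, and set
$$f=\Gamma g^2-g'^2-\frac{Ng^2}{r^2}.$$
On $(0,\rho]$ we have $f=\Gamma g^2-(\omega^2+N)(g/r)^2$, and on $[\rho,\infty)$ we have $f=g(\rho)^2D/r^2$. By Lemma 6, $g$ is nondecreasing while $\omega$ and $g/r$ are nonincreasing. So $f$ is bounded, continuous and nondecreasing, and it is positive on $[\rho,\infty)$.

**Proposition 8.** $\displaystyle\int_0^\sigma fU^2I\,dr\ge0$.

*Proof.* Define
$$c=\frac{gg'}{h\delta}=\frac{g^2\Theta}{rh}\quad\text{on }[0,\rho],\qquad\qquad c=\frac f{\beta q}\quad\text{on }[\rho,\infty).$$
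The two definitions agree at $\rho$, since $\Theta(\rho)=D(\rho)/(\rho q(\rho))$. So $c$ is positive and locally Lipschitz on $[0,\infty)$.

On $(0,\rho)$ we have
$$-\delta-\frac{2h'}h\le\frac{c'}c\le\frac{h'}\delta.\tag{4.6}$$
The upper bound holds because $c\delta=(g/r)^2\,\omega\,(r/h)$ is nonincreasing. For the lower bound, (4.3) gives $c'/c\ge\gamma-\delta-1/r-h'/h$, and we have $\gamma\ge0$ and $1/r\le h'/h$.

On $(\rho,\infty)$, (4.4) gives
$$\frac{rc'}c=\frac{2N}D-\frac NQ\ge-2.\tag{4.7}$$

Let $\bar h=h$ on $[0,\rho]$ and $\bar h=\beta$ on $[\rho,\infty)$. We claim that, for $r\neq\rho$,
$$\Phi(r,\xi):=f+c'\xi(\beta-\xi)+cP(r,\xi)\ge0\qquad\text{whenever }0\le\xi\le\bar h(r).\tag{4.8}$$

First, $\Phi(r,\bar h)=0$. For $r>\rho$ this follows from $P(r,\beta)=-\beta q$. For $r<\rho$ it follows from the last assertion of Lemma 5, because (4.1) gives
$$(c\,Iz^2h\delta)'=(Iz^2gg')'=-fIz^2 .$$

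Hence the quadratic polynomial $\Phi(r,\cdot)$ factors as $(\bar h-\xi)\,\ell(\xi)$, where
$$\ell(\xi)=c'(\bar h+\xi-\beta)+c\Big[2\lambda+\Big(\beta-\frac Nr\Big)(\bar h+\xi)\Big].$$
Since $\ell$ is affine, it suffices to check that $\ell(0)\ge0$ and $\ell(\bar h)\ge0$.

For $r<\rho$, equation (2.1) gives
$$\ell(0)=-c'\delta+c(\lambda+h'+h\delta),\qquad\ell(h)=c'(2h-\beta)+2c(h'+h\delta).$$
The upper bound in (4.6) gives $\ell(0)\ge0$. For $\ell(h)$ there are two cases.

- If $2h\le\beta$, then $0\le\beta-2h\le\delta$, and the upper bound in (4.6) gives $c'(2h-\beta)\ge-ch'$.
- If $2h>\beta$, then $0<2h-\beta\le h$, and the lower bound in (4.6) gives $c'(2h-\beta)\ge-c(h\delta+2h')$.

In both cases $\ell(h)\ge0$.

For $r>\rho$, (2.2) and (4.7) give
$$\ell(0)=c(\lambda+q)>0,\qquad\ell(\beta)=\beta c'+2cq\ge\frac{2c\beta}r(Q-1)\ge0 .$$
This proves (4.8).

By Proposition 4, $0\le a\le\bar h$ on $(0,\sigma)$. So (3.8) and (4.8) give
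$$\big(c\,IU^2a(\beta-a)\big)'+fU^2I\ \ge\ \Phi(r,a)\,U^2I\ \ge\ 0\qquad\text{a.e. on }(0,\sigma).$$
The function $c\,IU^2a(\beta-a)$ vanishes at $0$ and at $\sigma$. Integrating finishes the proof. ∎

### 4.3 Conclusion

We use the trial functions of Weinberger [We] and of Ashbaugh and Benguria. The function
$$x_0\mapsto\int_\Omega\Big(\int_0^{|x-x_0|}g\Big)u(x)^2\,dx$$
is $C^1$ and coercive. Place the origin at one of its minimum points. Then the bounded Lipschitz functions $\phi_i=g(|x|)x_i/|x|$ satisfy $\int_\Omega\phi_iu^2=0$.

Use $\phi_iu$ as trial functions for $\lambda_2(\Omega)$, apply (3.1), and sum over $i$. This gives
$$(\lambda_2(\Omega)-\lambda)\int_\Omega g^2u^2\le\int_\Omega\Big(g'^2+\frac{Ng^2}{|x|^2}\Big)u^2,$$
or equivalently
$$\big(\lambda_2(B_\rho)-\lambda_2(\Omega)\big)\int_\Omega g^2u^2\ge\int_\Omega f(|x|)u^2 .$$

Since $f$ is nondecreasing, the integral of $f(|x|)$ over a set is at least its integral over the centred ball of the same volume. Apply this to the superlevel sets of $u^2$, and then use Proposition 8:
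$$\int_\Omega f(|x|)u^2\ \ge\ \int_0^RfU^2I\ \ge\ \int_\sigma^RfU^2I\ \ge\ 0 .$$
If $\Omega$ is not a ball, then $\rho\le\sigma<R$, and the last integral is positive. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Put $\varphi(\xi)=2\xi-\xi^2$ and $s_0=s(\rho)$. On $(0,\rho]$ define
$$\eta_0=\frac{\lambda r}{nh}=\frac{zs}{\int_0^rzI}.$$
This function is decreasing, with values in $(0,1]$. From $(Ih)'=I(\lambda+h^2)$ we get
$$\Big(\frac{s^2}{Ih}\Big)'=\frac{\varphi(\eta_0)I}\lambda-\frac{s^2}I .$$
The torsion function of $B_\rho$ is $\frac{\rho^2-r^2}{2n}+\frac\rho{n\beta}$, so
$$T(B_\rho)=\frac{s_0\rho}{n\beta}+\frac{s_0\rho^2}{n(n+2)}=\frac1\lambda\int_0^\rho\varphi(\eta_0)I.\tag{5.1}$$

We bound $T(\Omega)$ from below by a similar integral over $(0,R)$. We then show that any loss on $(0,\rho)$ is compensated on $(\rho,\sigma)$.

**Step 1: a trial function.** Following Kohler-Jobin, we use a function of the first eigenfunction. Let
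$$m(r)=\frac{\int_0^rzI/U}{\int_0^rzI}\quad(0<r\le\rho),\qquad m(r)=m(\rho)\quad(\rho\le r\le R),$$
and let $m(0)=1/U(0)$. This is a running average of the increasing function $1/U$. So $m$ is nondecreasing and absolutely continuous, and $\eta:=Um$ takes values in $(0,1]$. By (2.1),
$$Um'=\lambda(1-\eta)/h\qquad\text{on }(0,\rho).$$

Put $\chi(r)=\int_r^RUm'$. This function is nonnegative and nonincreasing, and it vanishes on $[\rho,R]$. Since $(\eta+\chi)'=mU'$, we can write $\eta+\chi=\Psi(U)$ with $\Psi\in C^1[t_-,t_+]$ and $\Psi'(U)=m$. In particular, $\Psi(U)-U\Psi'(U)=\chi$.

Use $\Psi(u)/\lambda$ in the definition of $T$. By (3.1) with $\phi=\Psi(u)/u$, and by (3.2),
$$\begin{aligned}\lambda T(\Omega)&\ge\int_0^R\Big[\varphi(\eta+\chi)-\frac{\chi^2\kappa^2}\lambda\Big]I\\&=\int_0^R\varphi(\eta)I+\int_0^\rho\Big[2\chi(1-\eta)I-\frac{\chi^2H'}\lambda\Big].\end{aligned}$$
In the last integral, substitute $1-\eta=-h\chi'/\lambda$ and integrate the second term by parts, using $H(0)=\chi(\rho)=0$. The result is $\lambda^{-1}\int_0^\rho(-\chi^2)'\,W$, where $W=Ih-H\ge0$ as in (3.6). This is nonnegative, so
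$$\lambda T(\Omega)\ge\int_0^R\varphi(\eta)I.\tag{5.2}$$

**Step 2: comparison of $\eta$ with $\eta_0$.** On $(0,\rho]$ define
$$b(r)=\exp\int_r^\rho(y-h)_+,\qquad\theta(r)=\frac{b(r)}{s(r)}\int_0^r\frac Ib .$$
The function $b$ is bounded and nonincreasing, with $b(\rho)=1$. Hence $0<\theta\le1$, and $\theta/b$ is nondecreasing. It follows that
$$\big(s(1-\theta)\big)'=s\,|b'|\,\frac\theta b\le\theta(\rho)\,s\,|b'|.\tag{5.3}$$
Moreover,
$$\frac{\eta(r)}{\eta_0(r)}=\frac1{s(r)}\int_0^r\exp\Big(-\int_\tau^r(y-h)\Big)I(\tau)\,d\tau\ \ge\ \theta(r).$$

On $[\rho,R]$ put $V=U/U(\rho)\le1$ and $G(r)=\int_\rho^rVI$. On this interval $\eta=\eta(\rho)V\ge\theta(\rho)V\eta_0(\rho)$.

The function $\varphi$ is increasing on $[0,1]$, and $\varphi(\tau\xi)\ge\tau\varphi(\xi)$ for $\tau,\xi\in[0,1]$. Write $\varphi_0=\varphi(\eta_0(\rho))>0$. Then (5.1) and (5.2) give
$$\lambda\big(T(\Omega)-T(B_\rho)\big)\ge\theta(\rho)\varphi_0\,G(R)-\int_0^\rho(1-\theta)\varphi(\eta_0)I.\tag{5.4}$$

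**Step 3: the loss.** Almost everywhere on $(0,\rho)$ we have $\kappa\le a\le h<\beta$, and (3.3) gives
$$(\beta-a)(y-a)\le(a-\kappa)(a+\kappa-\beta)\le\tfrac12(a^2-\kappa^2).\tag{5.5}$$
Where $h\le\beta/2$, the middle term is nonpositive, so $y\le a\le h$. Thus $b'=0$ a.e. on $\{h\le\beta/2\}$.

Since $\eta_0$ is decreasing,
$$\frac{\varphi(\eta_0)I}s=\frac{\lambda(2-\eta_0)}h\le\varphi_0\,\frac{n\beta}{\rho h}.$$
Define
$$w(r)=2n\,s(r)\Big(1-\frac r\rho\Big),\qquad L(r)=\int_r^\rho w\,|b'| .$$
By (5.3) and Fubini's theorem,
$$\int_0^\rho(1-\theta)\varphi(\eta_0)I\le\theta(\rho)\varphi_0\int_0^\rho s\,|b'|\Big(\int_r^\rho\frac{n\beta}{\rho h}\Big)dr\le\theta(\rho)\varphi_0L(0).$$
The last step uses that only radii with $h(r)>\beta/2$ contribute. So (5.4) yields
$$\lambda\big(T(\Omega)-T(B_\rho)\big)\ge\theta(\rho)\varphi_0\,\big(G(R)-L(0)\big).\tag{5.6}$$
It remains to prove $G(\sigma)\ge L(0)$. We do this by estimating $W(\rho)$ from both sides.

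**Step 4: a lower bound for $W(\rho)$.** By (5.5),
$$I(a^2-\kappa^2)\ge2I(\beta-a)(y-h)_+=2(W+I\delta)\frac{|b'|}b .$$
Insert this in (3.6) and discard the term $aW\ge0$. With $Z=z\delta$, we obtain
$$(zb^2W)'\ge2IZ\,b\,|b'|.\tag{5.7}$$

By (2.1),
$$Z'=-z(h\delta+h')\le-hZ,\qquad Z''=\Big(\frac{Nh}r-\lambda\Big)Z+Nz\Big(\frac hr\Big)' .$$
Therefore
$$r\Big(\frac Zr\Big)''=Z''-\frac{2Z'}r+\frac{2Z}{r^2}\ge\Big(\frac{(n+1)h}r-\lambda\Big)Z\ge0 .$$
So $Z/r$ lies above its tangent at $\rho$, that is, $Z/r\ge z(\rho)q(\rho)(1-r/\rho)$. Equivalently, $2IZ\ge z(\rho)q(\rho)w$. Integrating (5.7) gives
$$W(\rho)\ge q(\rho)\int_0^\rho w\,b\,|b'| .$$

Next, $\max w=2\big(\tfrac n{n+1}\big)^{n+1}s_0\le s_0$. Hence $L(r)\le s_0(b(r)-1)$, that is, $b\ge1+L/s_0$. Since $w|b'|=-L'$, we conclude that
$$W(\rho)\ge q(\rho)\Big(L(0)+\frac{L(0)^2}{2s_0}\Big).\tag{5.8}$$

**Step 5: an upper bound for $W(\rho)$.** Integrate (3.7) over $(\rho,\sigma)$ and use $h(\rho)=a(\sigma)=\beta$. This gives
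$$W(\rho)\le\int_\rho^\sigma qV^2I .$$
For $r\ge\rho$, (2.2) and Bernoulli's inequality give
$$q(r)=q(\rho)+\frac{N\beta}\rho\Big(1-\frac\rho r\Big)\le q(\rho)\Big(1+n\Big(\frac r\rho-1\Big)\Big)\le q(\rho)\frac{s(r)}{s_0}.$$
Since $V\le1$ is decreasing, $sV\le s_0+(s-s_0)V\le s_0+G$. Hence $qV^2I\le q(\rho)(1+G/s_0)G'$, and so
$$W(\rho)\le q(\rho)\Big(G(\sigma)+\frac{G(\sigma)^2}{2s_0}\Big).\tag{5.9}$$

Comparing (5.8) and (5.9) gives $G(\sigma)\ge L(0)$. By (5.6),
$$\lambda\big(T(\Omega)-T(B_\rho)\big)\ge\theta(\rho)\varphi_0\int_\sigma^RVI\ \ge\ 0 .$$
The last integral is positive unless $\Omega$ is a ball, by Proposition 4. The equivalent formulation in Theorem 2 follows because $T(B_r)$ is strictly increasing and $\lambda_1(B_r)$ is strictly decreasing. ∎

## 6. Proof of Corollary 3

By Theorem 2,
$$\lambda_1(\Omega)T(\Omega)^\alpha\ge\lambda_1(B_\rho)T(B_\rho)^\alpha,$$
strictly unless $\Omega$ is a ball. Proposition 4, applied to a component carrying $\lambda_1$, gives $|B_\rho|\le|\Omega|$. It therefore suffices to show that $\lambda_1(B_\rho)T(B_\rho)^\alpha$ decreases in $\rho$.

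Write $k=h/r=\sum_{i\ge0}k_ir^{2i}$, where $k_i>0$. By (2.1), $rk'+nk=\lambda+h^2$, so
$$h^2=\sum_{i\ge1}(2i+n)k_ir^{2i}\le\frac{n+2}2\,rk' .$$
Evaluate this at $r=\rho$. With $x=\beta\rho$ and $Q=Q(\rho)=\rho h'(\rho)/\beta$, we get
$$Q-1=\frac{\rho k'(\rho)}{k(\rho)}\ge\frac{2x}{n+2}.$$

By scaling, $h(r)=\sqrt\lambda\,h_1(\sqrt\lambda\,r)$, where $h_1$ does not depend on $\lambda$. Differentiating the relation $h(\rho)=\beta$ at fixed $\beta$ gives
$$-\frac{d\log\lambda_1(B_\rho)}{d\log\rho}=\frac{2Q}{Q+1}\ge1+\frac x{n+2+x}.$$
On the other hand, (5.1) gives
$$\frac{d\log T(B_\rho)}{d\log\rho}=n+1+\frac x{n+2+x}.$$
For $\alpha\le1/(n+1)$, the logarithmic derivative of $\lambda_1(B_\rho)T(B_\rho)^\alpha$ is therefore negative. ∎

## References

[AB1] M. S. Ashbaugh, R. D. Benguria, *A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions*, Ann. of Math. 135 (1992), 601–628.

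[AB2] M. S. Ashbaugh, R. D. Benguria, *A second proof of the Payne–Pólya–Weinberger conjecture*, Comm. Math. Phys. 147 (1992), 181–190.

[AEG] W. Arendt, A. F. M. ter Elst, J. Glück, *Strict positivity for the principal eigenfunction of elliptic operators with various boundary conditions*, Adv. Nonlinear Stud. 20 (2020), 633–650.

[ANT] A. Alvino, C. Nitsch, C. Trombetti, *A Talenti comparison result for solutions to elliptic problems with Robin boundary conditions*, Comm. Pure Appl. Math. 76 (2023), 585–603.

[BCS] G. Buttazzo, S. Cito, F. Solombrino, *Relations between principal eigenvalue and torsional rigidity with Robin boundary conditions*, Milan J. Math. 94 (2026), 369–386.

[BG] D. Bucur, A. Giacomini, *The Saint-Venant inequality for the Laplace operator with Robin boundary conditions*, Milan J. Math. 83 (2015), 327–343.

[Bo] M.-H. Bossel, *Membranes élastiquement liées: extension du théorème de Rayleigh–Faber–Krahn et de l'inégalité de Cheeger*, C. R. Acad. Sci. Paris Sér. I 302 (1986), 47–50.

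[Ch] G. Chiti, *A reverse Hölder inequality for the eigenfunctions of linear second order elliptic operators*, Z. Angew. Math. Phys. 33 (1982), 143–148.

[Da] D. Daners, *A Faber–Krahn inequality for Robin problems in any space dimension*, Math. Ann. 335 (2006), 767–785.

[DSh] Q. Dai, F. Shi, *PPW and Chiti type inequalities for the eigenvalue problem of Robin Laplacian*, arXiv:1402.2338.

[DSu] G. Dai, Y. Sun, *Upper bounds for the ratio of the first two eigenvalues of the Robin Laplacian*, arXiv:2511.20988.

[He] A. Henrot, *Minimization problems for eigenvalues of the Laplacian*, J. Evol. Equ. 3 (2003), 443–461.

[KJ] M.-T. Kohler-Jobin, *Une méthode de comparaison isopérimétrique de fonctionnelles de domaines de la physique mathématique, I*, Z. Angew. Math. Phys. 29 (1978), 757–766.

[La] R. S. Laugesen, *The Robin Laplacian: spectral conjectures, rectangular theorems*, J. Math. Phys. 60 (2019), 121507.

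[MP] A. L. Masiello, G. Paoli, *A rigidity result for the Robin torsion problem*, J. Geom. Anal. 33 (2023).

[Ni] R. Nittka, *Regularity of solutions of linear second order elliptic and parabolic boundary value problems on Lipschitz domains*, J. Differential Equations 251 (2011), 860–880.

[PS] L. E. Payne, P. W. Schaefer, *Eigenvalue and eigenfunction inequalities for the elastically supported membrane*, Z. Angew. Math. Phys. 52 (2001), 888–895.

[We] H. F. Weinberger, *An isoperimetric inequality for the N-dimensional free membrane problem*, J. Rational Mech. Anal. 5 (1956), 633–636.
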